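\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\RS}{\operatorname{RS}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\viol}{\operatorname{viol}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\unsat}{\operatorname{UNSAT}}

\title{Reed-Solomon Proximity Proofs with Polylogarithmic Leakage\\[2mm]
{\Large with Applications to Zero-Knowledge PCPs of Nearly Optimal Length}}
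\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every circuit of size $s$ and every query bound $b$, we construct a probabilistically checkable proof of satisfiability of length $(s+b)\polylog(s+b)$. It is verified with $O(1)$ non-adaptive bit queries, and it is perfect zero knowledge against $b$ adaptive queries. The dependence on $b$ is optimal up to the polylogarithmic factor. With polylogarithmically many verifier queries, we obtain quasilinear-length proofs that remain perfect zero knowledge when a constant fraction of their bits is read.

The main ingredient is a quasilinear-length proximity proof for Reed-Solomon codes in which any $t$ symbols reveal no more than $t\polylog n$ values of the encoded polynomial. We obtain it by running the Ben-Sasson--Sudan recursion on grids that are product expanding with an absolute constant. We prove this expansion by the polynomial-hull method that Chen, Huang, Liu, and Tang developed for quantum locally testable codes. Expansion of the line codes gives soundness, and expansion of their duals bounds the leakage.
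\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A probabilistically checkable proof (PCP) convinces a verifier that a circuit is satisfiable, although the verifier reads only a few of its bits. For circuits of size $s$, a proof of length $s\polylog s$ and a constant number of queries suffice~\cite{BS08,Din07}. Such a proof is a very redundant encoding of a satisfying assignment, and a reader who chooses her own queries can usually learn part of that assignment.

Zero-knowledge PCPs, introduced by Kilian, Petrank, and Tardos~\cite{KPT97}, prevent this. The proof is randomized, and the view of any reader who makes at most $b$ queries can be simulated without the assignment. The number $b$ is called the \emph{query bound}. Unless $\mathsf{NP}\subseteq\mathsf{BPP}$, a proof must be longer than its query bound, since otherwise one could simulate the whole proof and run the verifier on it.

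The natural target is therefore length close to $s+b$. Gur, O'Connor, and Spooner~\cite{GOS25} constructed constant-query zero-knowledge PCPs of length polynomial in $s$ and $b$. The shortest ones we know of, due to Gur, Spooner, and Zeilberger~\cite{GSZ26}, have length $\widetilde O(s+b^2)$.\footnote{The parameters of~\cite{GSZ26} and the description of the PCPs in~\cite{BV26} are quoted from memory. No proof in this paper depends on them.} These proofs protect the assignment against about the square root of their length. This leaves the following question.

\begin{quote}
\centering\emph{Can a constant-query PCP of quasilinear length be zero knowledge against nearly as many queries as it has bits?}
\end{quote}

\subsection{Main results}

We show that it can.

\begin{theorem}[Nearly optimal zero-knowledge PCPs]\label{thm:main}
For every Boolean circuit of size $s$ and every integer $b\ge1$, there is a binary PCP of satisfiability with length
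\[
 (s+b)\cdot\polylog(s+b)
\]
that is perfect zero knowledge against $b$ adaptive queries. The verifier makes $O(1)$ non-adaptive queries, has perfect completeness, and has soundness error $1/2$. The prover, verifier, and simulator run in time polynomial in $s+b$.
\end{theorem}

All implied constants are absolute. In particular, for polynomial $T$ and $b$, every language in $\mathsf{NTIME}(T)$ has such a PCP of length $\widetilde O(T+b)$. If the verifier may read more, the gap between length and query bound drops to a constant.

\begin{theorem}[Zero knowledge against a constant fraction]\label{thm:fraction}
There is an absolute constant $\delta>0$ such that every circuit of size $s$ has a binary PCP of satisfiability, of length $L=s\polylog s$, that is perfect zero knowledge against $\delta L$ adaptive queries. The verifier makes $\polylog s$ non-adaptive queries. Completeness, soundness, and running times are as in Theorem~\ref{thm:main}.
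\end{theorem}

We do not achieve a constant fraction and constantly many queries at the same time. We also make no attempt to optimize the exponents of the logarithms, which are large.

\subsection{Technical overview}

\paragraph{The linear problem.}
An algebraic PCP consists of tables of polynomials, together with \emph{proximity proofs} certifying that the tables have low degree. The tables are easy to protect. The assignment is stored on a set of $n$ points outside the tables, and we add random multiples of the polynomial vanishing on that set. Any $n$ evaluations elsewhere are then uniformly random. The difficulty lies in the proximity proofs, where a single symbol may depend on a whole table. We need a randomized proximity proof for a polynomial $f$ in which $t$ symbols determine nothing about $f$ beyond $t\polylog n$ of its values.

\paragraph{The recursion.}
Following Ben-Sasson and Sudan~\cite{BS08}, we write
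\[
 f(x)=Q(x,x^{m_1}),
\]
tabulate $Q$ on a grid $S\times T$, and prove recursively that its rows and columns have low degree. We choose $Q$ at random by adding $(y-x^{m_1})R(x,y)$ for a random $R$. The recursion has depth $O(\log\log n)$, so each level may lose a constant factor and no more.

Suppose that a linear combination $\psi$ of grid entries depends only on $f$. Then $\psi$ annihilates every $(y-x^{m_1})R$, so $(y-x^{m_1})\psi$ belongs to the dual of a tensor product of Reed-Solomon codes. This dual is spanned by words supported on single rows and columns. A row reveals the $m_1$ values of $f$ at the points where it meets the curve $y=x^{m_1}$, and a column reveals one value. The leakage is therefore proportional to $|\psi|$ if the dual word can be written using lines of total length $O(|\psi|)$.

\paragraph{Product expansion.}
This last condition is \emph{product expansion}, and it depends on the grid. If $S=T$ and the degrees are low, the diagonal supports a dual word of weight $O(|S|)$, although the grid has $|S|^2$ points.

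Chen, Huang, Liu, and Tang~\cite{CHLT26} met the same obstruction when constructing good quantum locally testable codes. They showed that on grids with arithmetically unrelated sides, both Reed-Solomon codes and their duals expand, with a constant independent of the length. Their method enlarges the support of a word to its \emph{polynomial hull}, which is only a constant factor larger, and then decomposes the word along the lines inside the hull. We apply this method at every level of the recursion, once for soundness and once for leakage.

\paragraph{Nested grids.}
The sides of the grids in~\cite{CHLT26} have different Frobenius periods. Our recursion would need a new period at each leaf, and the field would become too large. We instead work in a prime field with the group $\mu_n$ of $n$th roots of unity, where $n$ is a product of distinct small primes. Every splitting $m=m_1m_2$ of a divisor of $n$ then has coprime factors. A theorem of Corvaja and Zannier~\cite{CZ13} shows that curves contain few points of $\mu_{m_1}\times\mu_{m_2}$, and this replaces the Frobenius argument.

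One further problem remains. The curve $y=x^{m_1}$ must miss the grid, because a row and a column crossing on the curve would reveal a derivative of $f$. So the columns sit outside the domain of $f$, and they leak values at new points. These points enlarge the grid that must be analyzed one level higher. We show that they always form a small set that stays off the curve, and that expansion tolerates small arbitrary additions to the two sides.

\subsection{Related work}

The zero-knowledge PCPs of~\cite{KPT97,IMS12} have adaptive honest verifiers. Hazay, Venkitasubramaniam, and Weiss~\cite{HVW21} obtained non-adaptive verification with a quadratic gap between the honest query complexity and the query bound. The algebraic constructions of~\cite{GOS24,GOS25} reached constant query complexity. With one more round of interaction, proximity proofs can be masked using a verifier challenge, as shown by Ben-Sasson, Chiesa, Gabizon, and Virza~\cite{BCGV16}. Our masking of the tables is the standard one used there. Without zero knowledge, Gay and Jeronimo~\cite{GJ26b} recently obtained constant-query PCPs of length $O(s\log s)$.

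Inner generation was introduced by Kalachev and Panteleev~\cite{KP25}. Product expansion of Reed-Solomon codes in every dimension is central to the quantum codes of~\cite{GJ26a,BLN26,CHLT26}. Lemma~\ref{lem:hull} below is the hull lemma of~\cite{CHLT26}, with a separate degree in each variable.

\paragraph{Comparison with the closest works.}
Bafna and Vyas~\cite{BV26} were the first to connect product expansion with privacy of PCPs. Their private PCPs make polynomially many queries. They also proved two-factor product expansion for multiplicative subgroups of coprime orders, and we believe the use of torsion-point bounds for this purpose originates with them. Theorem~\ref{thm:expansion} extends their setting to unions of cosets with extra points, and we claim no novelty for the case of two subgroups.

The construction of~\cite{GSZ26} also builds on~\cite{BS08,Din07}. Relative to it, Theorem~\ref{thm:main} replaces $b^2$ by $b$. Our contribution is the recursive proximity proof with polylogarithmic leakage, together with its simulator.

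\paragraph{Roadmap.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:framework} defines leakage and turns a leakage bound into an efficient simulator. Section~\ref{sec:construction} builds the proximity proofs. Section~\ref{sec:expansion} proves product expansion and derives their soundness and leakage. Section~\ref{sec:pcp} proves the main theorems. Appendix~\ref{app:curves} counts grid points on curves, and Appendix~\ref{app:inner} proves inner generation.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We work over a prime field $\F=\F_p$ with algebraic closure $\overline\F$. For $m\mid p-1$, let $\mu_m\subseteq\F^\times$ be the subgroup of order $m$. We write $|w|$ for Hamming weight and $\dist$ for unnormalized Hamming distance. The code $\RS(D,d)\subseteq\F^D$ consists of the evaluations on $D$ of polynomials of degree less than $d$.

We regard a vector indexed by points as a functional on polynomials, by $\langle\varphi,f\rangle=\sum_x\varphi(x)f(x)$. A nonzero vector of weight at most $d$ cannot annihilate all univariate polynomials of degree less than $d$. Multiplying the coordinates of $\RS(D,d)$ by the scalars $v_D(x)=\prod_{x'\in D\setminus\{x\}}(x-x')^{-1}$ gives exactly the annihilator of the polynomials of degree less than $|D|-d$.

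\subsection{Zero-knowledge PCPs}

A PCP of satisfiability has a randomized prover, which maps a circuit and a satisfying assignment to a proof, and a verifier with query access to the proof. Perfect completeness means that honest proofs are always accepted. Soundness error $1/2$ means that for an unsatisfiable circuit, every string is rejected with probability at least $1/2$.

\begin{definition}[Perfect zero knowledge]
The PCP is \emph{perfect zero knowledge against $b$ queries} if there is a stateful simulator with the following property. For every satisfiable circuit, every satisfying assignment, and every adaptive reader making at most $b$ queries, the answers of the simulator have exactly the distribution of the answers from an honest proof. The simulator is given only the circuit and the queries.
\end{definition}

Algorithms may sample uniform elements of $\F_p$. With unbiased bits, rejection sampling does this exactly in expected polynomial time.

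\subsection{Gap amplification}

A constraint graph has variables on its vertices and constraints on its edges. Let $\unsat(G)$ be the least fraction of violated edges over all assignments.

\begin{theorem}[Dinur {\cite[Theorem~1.5]{Din07}}]\label{thm:dinur}
There is an alphabet $\Sigma_0$ such that every alphabet $\Sigma$ has constants $A,\alpha>0$ with the following property. A constraint graph $G$ over $\Sigma$ can be transformed in polynomial time into a constraint graph $G'$ over $\Sigma_0$, at most $A$ times larger, such that $G'$ is satisfiable if $G$ is, and $\unsat(G')\ge\min\{2\unsat(G),\alpha\}$.
\end{theorem}

We also use that the completeness map in this theorem is \emph{local}: each symbol of the new satisfying assignment is a fixed function of $O(1)$ symbols of the old one. This holds for each of the three steps of the transformation. Preprocessing copies values. Powering gives a vertex the values in a ball of constant radius in a graph of constant degree. Composition gives each new variable a value determined by the two endpoints of one edge.

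\subsection{Grids and line words}

For finite sets $S,T\subseteq\F$, the \emph{lines} of the grid $S\times T$ are its rows $S\times\{y\}$ and its columns $\{x\}\times T$. For $h=(h_1,h_2)$, put
\[
 \cB_h=\{M\in\F^{S\times T}:\langle M,R\rangle=0\text{ whenever }\deg_xR<h_1\text{ and }\deg_yR<h_2\}.
\]
A \emph{line word} is a vector supported on a row that annihilates the polynomials in $x$ of degree less than $h_1$, or a vector supported on a column that annihilates the polynomials in $y$ of degree less than $h_2$. Since $\cB_h$ is the dual of a tensor product, it is spanned by the line words.

\section{Simulation framework for linear proximity proofs}\label{sec:framework}

\subsection{Soundness and leakage}

\begin{definition}[Linear proximity proof]
Let $d\le|D|$. A \emph{linear proximity proof} for $\RS(D,d)$ consists of a set $J$ of auxiliary coordinates and a list of checks on words $w\in\F^{D\sqcup J}$. Each check requires the restriction of $w$ to some set of coordinates to lie in a given subspace. The space $W$ of words passing all checks must satisfy $W|_D=\RS(D,d)$. The \emph{size} is $|J|$ plus the number of checks.
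\end{definition}

For $w\in W$, let $f_w$ be the polynomial of degree less than $d$ that agrees with $w$ on $D$. Put $W_0=\{w\in W:f_w=0\}$. The \emph{honest proof for $f$} is a uniformly random $w\in W$ with $f_w=f$. For an arbitrary word $w$, let $\viol(w)$ be the number of checks it violates.

\begin{definition}[Soundness and leakage factors]\label{def:factors}
The proof has \emph{soundness factor} $\sigma$ if every word $w$ satisfies
\[
 \dist(w|_D,\RS(D,d))\le\sigma\viol(w).
\]
It has \emph{leakage factor $c$ into $X\subseteq\F^\times$} if for every $\psi\in\F^{D\sqcup J}$ orthogonal to $W_0$ there is $\varphi\in\F^X$ with
\[
 |\varphi|\le c|\psi|,\qquad \langle\psi,w\rangle=\langle\varphi,f_w\rangle\quad(w\in W).
\]
\end{definition}

\subsection{From leakage to simulation}

The leakage factor concerns one linear combination at a time, and it is only an existence statement. The minimum distance of Reed-Solomon codes upgrades it to an efficient adaptive simulation.

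\begin{lemma}[Simulation]\label{lem:simulation}
Suppose the proof has leakage factor $c$ into $X$. There is a stateful algorithm, with oracle access to the values of $f$ on $X$, that answers up to $d/(3c)$ adaptive queries exactly as the honest proof for $f$ would. After $t$ queries it has used at most $2ct$ values of $f$. Its running time is polynomial in $p$ and the size of the proof.
\end{lemma}

\begin{proof}
Let $U$ be a set of at most $d/(3c)$ coordinates, and let $\Psi_U$ be the space of vectors supported on $U$ and orthogonal to $W_0$. Each $\psi\in\Psi_U$ has a representative $\varphi(\psi)$ as in Definition~\ref{def:factors}, of weight at most $c|U|\le d/3$. It is the only representative of weight at most $d/3$, since the difference of two would annihilate all polynomials of degree less than $d$. For the same reason $\varphi(\psi)+\varphi(\psi')-\varphi(\psi+\psi')=0$, so $\varphi$ is linear.

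Let $\Lambda(U)$ be the union of the supports of the vectors in $\varphi(\Psi_U)$. A uniformly random vector of this space has expected weight $(1-1/p)|\Lambda(U)|$. Hence $|\Lambda(U)|\le2c|U|$. By uniqueness, $\Lambda(U)$ increases with $U$. To compute it, take a basis of $\Psi_U$. For each basis vector, linear algebra gives the values $\langle\varphi(\psi),x^i\rangle$ for $i<d$, and Reed-Solomon syndrome decoding~\cite{Mas69} recovers $\varphi(\psi)$.

Suppose that $f_w$ and $f_{w'}$ agree on $\Lambda(U)$. Then $w-w'$ is orthogonal to $\Psi_U$, so $(w-w')|_U\in W_0|_U$. The honest proof for $f_w$ restricts to a uniform element of $w|_U+W_0|_U$. Therefore the honest proofs for $f_w$ and $f_{w'}$ have the same distribution on $U$.

Now let $U$ consist of the earlier queries and the current query $z$. The algorithm reads $f$ on $\Lambda(U)$ and interpolates any $f'$ of degree less than $d$ with these values. It samples the honest proof for $f'$, conditioned on the earlier answers, and returns its entry at $z$. By the preceding paragraph, this entry has the same conditional distribution as in the honest proof for $f$. Induction on the number of queries finishes the proof.
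\end{proof}

\section{Proximity proofs on unions of cosets}\label{sec:construction}

\subsection{Groups and colors}\label{sec:groups}

Write $\omega(m)$ for the number of prime factors of $m$, and put $k(m)=\lceil\log_2\omega(m)\rceil$. Fix the following data.
\begin{itemize}[itemsep=0pt]
\item A product $n$ of distinct primes, each larger than $70$.
\item A prime $q$ larger than $6\omega(n)$ and larger than every prime factor of $n$.
\item A prime $p\equiv1\pmod{nq}$.
\end{itemize}
Each $x\in\mu_{nq}$ is uniquely a product of an element of $\mu_q$ and an element of $\mu_n$. We call the first factor the \emph{color} of $x$. For $m\mid n$, taking $m$th powers permutes the colors. For a set $C$ of colors, write $C^m=\{\gamma^m:\gamma\in C\}$.

\begin{definition}[Admissible codes]
Let $m>1$ divide $n$. A \emph{palette} for $m$ is a set $C\subseteq\mu_q$ of size $6(\omega(m)-1)$. A pair $(D,d)$ is \emph{admissible} for $(m,C)$ if $D\subseteq\mu_{nq}$ is a union of six or seven cosets of $\mu_m$, no point of $D$ has its color in $C$, and $2m-4\le d\le4m$.
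\end{definition}

\subsection{The recursion}

We define a set $E(m,C)$ of \emph{extra points}, which does not depend on $(D,d)$, and a linear proximity proof for each admissible $\RS(D,d)$.

If $m$ is prime, put $E(m,C)=\varnothing$ and $J=\varnothing$, and use the single check $w\in\RS(D,d)$.

Otherwise, write $m=m_1m_2$ with $\omega(m_1)=\lceil\omega(m)/2\rceil$. Then $m_1,m_2$ are coprime and $k(m_i)\le k(m)-1$. Partition $C$ into a set $C_0$ of six colors and palettes $C_1,C_2$ for $m_1,m_2$. Make these choices by a rule depending only on $(m,C)$. Put
\begin{gather*}
 S=C_0\mu_{m_1},\qquad E_1=E(m_1,C_1),\qquad E_2=E(m_2,C_2^{m_1}),\\
 E(m,C)=S\cup E_1\cup\{x\in\F:x^{m_1}\in E_2\}.
\end{gather*}
Given $(D,d)$, put $T=\{x^{m_1}:x\in D\}$, and let $D_y=\{x\in D:x^{m_1}=y\}$ for $y\in T$. Define $d_1,d_2$ by
\begin{equation}\label{eq:degrees}
 2m_1<d_1\le3m_1,\qquad d=d_1+m_1(d_2-1).
\end{equation}
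We identify the coordinate $x\in D$ with the point $(x,x^{m_1})$ of the plane. The auxiliary coordinates are the points of $S\times T$, together with the auxiliary coordinates of the following proofs. The checks are the checks of these proofs.
\begin{itemize}[itemsep=0pt]
\item For each $y\in T$, the proof with parameters $(m_1,C_1)$ that the entries on $(S\cup D_y)\times\{y\}$ lie in $\RS(S\cup D_y,d_1)$.
\item For each $x\in S$, the proof with parameters $(m_2,C_2^{m_1})$ that the entries on $\{x\}\times T$ lie in $\RS(T,d_2)$.
\end{itemize}
We call these the \emph{line proofs}. They have pairwise disjoint sets of auxiliary coordinates.

\begin{lemma}[Admissibility and extra points]\label{lem:extra}
The set $E=E(m,C)$ lies in $C\mu_m$, and $|E|\le m/10-7$. If $m$ is composite, then:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item the pairs $(S\cup D_y,d_1)$ and $(T,d_2)$ are admissible for their line proofs;
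\item each $y\in T\cup E_2$ has $m_1$ distinct $m_1$th roots, all in $D\cup E$;
\item $y\ne x^{m_1}$ for every $(x,y)\in(S\cup E_1)\times(T\cup E_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\omega(m)$. For prime $m$ we have $|E|=0\le m/10-7$. Let $m$ be composite. By induction, $E_1\subseteq C_1\mu_{m_1}$ and $E_2\subseteq C_2^{m_1}\mu_{m_2}$. The map $x\mapsto x^{m_1}$ sends a coset $\gamma\mu_m$ onto $\gamma^{m_1}\mu_{m_2}$, and its fibers are cosets of $\mu_{m_1}$. This proves (ii) and the inclusion $E\subseteq C\mu_m$. Moreover,
\[
 |E|\le6m_1+\frac{m_1}{10}+m_1\Bigl(\frac{m_2}{10}-7\Bigr)=\frac m{10}-\frac{9m_1}{10}\le\frac m{10}-7.
\]

The sets $S$ and $D$ have different colors. So $S\cup D_y$ is a union of seven cosets of $\mu_{m_1}$, and it has no color in $C_1$. The set $T$ is a union of six or seven cosets of $\mu_{m_2}$, and it has no color in $C^{m_1}$. By~\eqref{eq:degrees},
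\[
 2m_2-4\le d/m_1-2\le d_2\le d/m_1\le4m_2.
\]
This proves (i). In (iii), the color of $x^{m_1}$ lies in $(C_0\cup C_1)^{m_1}$, while the color of $y$ lies in $C_2^{m_1}$ or outside $C^{m_1}$.
\end{proof}

\begin{lemma}[Solutions and size]\label{lem:solutions}
The construction is a linear proximity proof for $\RS(D,d)$ of size at most $55^{k(m)}m$, and each check reads at most $7q$ coordinates. If $m$ is composite, every $w\in W$ agrees on $D\sqcup(S\times T)$ with a unique polynomial $Q_w$ satisfying
\begin{equation}\label{eq:bidegree}
 \deg_xQ_w<d_1,\qquad\deg_yQ_w<d_2.
\end{equation}
Every polynomial with these degree bounds occurs, and $f_w(x)=Q_w(x,x^{m_1})$.
\end{lemma}

\begin{proof}
The prime case is immediate, since then $|D|\le7q$. Let $m$ be composite and $w\in W$. By induction, the rows and columns of $w$ on $S\times T$ are Reed-Solomon codewords. They are therefore the evaluations of a unique $Q_w$ satisfying~\eqref{eq:bidegree}. The polynomial of row $y$ agrees with $Q_w(\cdot,y)$ on $S$, and $|S|\ge d_1$, so the two also agree on $D_y$. Conversely, the evaluations of any such $Q$ extend to a solution of every line proof.

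Since $d_1\ge m_1$, the exponents $i+m_1j$ with $0\le i<d_1$ and $0\le j<d_2$ are exactly $0,\dots,d-1$. Thus $W|_D=\RS(D,d)$.

With $k=k(m)$, the size is at most $42m+7m_2\cdot55^{k-1}m_1+6m_1\cdot55^{k-1}m_2\le55^km$.
\end{proof}

\section{Product expansion}\label{sec:expansion}

\subsection{Product expansion on coprime grids}

Throughout this subsection, $m_1,m_2$ are coprime integers with $m_1m_2\mid p-1$. We call $S\times T$ a \emph{coprime grid} if $S$ consists of between one and seven cosets of $\mu_{m_1}$ and at most $m_1/10$ further points of $\F$, and $T$ has the same form with $m_2$ in place of $m_1$. Put
\[
 \eta=10^{-12},\qquad K=2(8/\eta)^2.
\]

\begin{theorem}[Uniform product expansion]\label{thm:expansion}
Let $S\times T$ be a coprime grid, and let $h_1\ge m_1$ and $h_2\ge m_2$. Every $M\in\cB_h$ is a sum of line words supported on lines of total length at most $K|M|$.
\end{theorem}

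There is no restriction on the ratio $m_1/m_2$. Put $r_i=\lfloor\eta m_i\rfloor$, and let $\mathcal P$ be the space of polynomials over $\overline\F$ with $\deg_x\le r_1$ and $\deg_y\le r_2$. For $U\subseteq S\times T$, let $\hull(U)$ be the set of grid points at which every member of $\mathcal P$ that vanishes on $U$ also vanishes.

\begin{lemma}[Polynomial hulls, after {\cite[Section~5.1]{CHLT26}}]\label{lem:hull}
The set $Z=\hull(U)$ contains $U$ and satisfies $|Z|\le(8/\eta)^2|U|$. If $Z\ne S\times T$, then $Z$ is the zero set on the grid of a nonzero polynomial in $\mathcal P$.
\end{lemma}

\begin{proof}
As functionals on $\mathcal P$, the evaluations at points of $Z$ lie in the span of the evaluations at points of $U$. The evaluations on an $(r_1+1)\times(r_2+1)$ subgrid are independent. So every such subgrid contains at most $|U|$ points of $Z$. Averaging over subgrids gives
\[
 |Z|\le|U|\,\frac{|S|\,|T|}{(r_1+1)(r_2+1)}\le(8/\eta)^2|U|.
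\]
Within the space of members of $\mathcal P$ vanishing on $U$, each grid point outside $Z$ defines a proper subspace. Since $\overline\F$ is infinite, some polynomial avoids all of these subspaces.
\end{proof}

The next statement is proved in Appendix~\ref{app:inner}.

\begin{theorem}[Inner generation]\label{thm:inner}
Under the hypotheses of Theorem~\ref{thm:expansion}, let $Z$ be the zero set on the grid of a nonzero $P\in\mathcal P$. Every $M\in\cB_h$ supported on $Z$ is a sum of line words on lines contained in $Z$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
Let $Z=\hull(\supp M)$. Then $M$ is a sum of line words on lines contained in $Z$. This is automatic if $Z$ is the whole grid, and otherwise follows from Lemma~\ref{lem:hull} and Theorem~\ref{thm:inner}. Distinct rows are disjoint, as are distinct columns. Hence these lines have total length at most $2|Z|\le K|M|$.
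\end{proof}

\subsection{From product expansion to soundness and leakage}

\begin{theorem}[Reed-Solomon proximity proofs]\label{thm:proximity}
Let $(D,d)$ be admissible for $(m,C)$, and put $a=K+1$ and $k=k(m)$. The proof of Section~\ref{sec:construction} has soundness factor $7qa^k$, and it has leakage factor $a^k$ into $D\cup E(m,C)$.
\end{theorem}

\begin{proof}
If $m$ is prime, soundness holds because $|D|\le7q$, and for leakage we take $\varphi=\psi$. Let $m$ be composite, and assume the theorem for the line proofs.

\paragraph{Soundness.}
Fix a word $w$. Let $u_y$ be a polynomial of degree less than $d_1$ closest to $w$ on $(S\cup D_y)\times\{y\}$. Let $v_x$ be a polynomial of degree less than $d_2$ closest to $w$ on $\{x\}\times T$. Let $\Delta$ be the sum of all these distances. Each check belongs to one line proof, so
\[
 \Delta\le7qa^{k-1}\viol(w).
\]
The array $M(x,y)=u_y(x)-v_x(y)$ on $S\times T$ has weight at most $\Delta$. After scaling its entries by $v_S(x)v_T(y)$, it lies in $\cB_h$ for
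\[
 h=(|S|-d_1,\ |T|-d_2),\qquad h_1\ge3m_1,\quad h_2\ge2m_2.
\]
Apply Theorem~\ref{thm:expansion} and undo the scaling. This gives $M=M'+M''$, where the rows of $M'$ lie in $\RS(S,d_1)$, the columns of $M''$ lie in $\RS(T,d_2)$, and $M'$ has at most $K\Delta/|S|$ nonzero rows. The array
\[
 u_y(x)-M'(x,y)=v_x(y)+M''(x,y)
\]
has Reed-Solomon rows and columns, so it is the table of a polynomial $Q$ satisfying~\eqref{eq:bidegree}. We have $Q(\cdot,y)=u_y$ whenever row $y$ of $M'$ is zero. Each $D_y$ has $m_1\le|S|$ points. Hence $w|_D$ differs from $Q(x,x^{m_1})$ in at most $\Delta+K\Delta=a\Delta$ places.

\paragraph{Leakage of the line proofs.}
Let $\psi$ be orthogonal to $W_0$. Consider one line proof, and let $\psi'$ be the part of $\psi$ on its auxiliary coordinates. A solution of this line proof whose polynomial is zero extends by zero to an element of $W_0$. So $\psi'$ is orthogonal to all such solutions. By induction, $\langle\psi',w\rangle$ is a fixed combination of at most $a^{k-1}|\psi'|$ values of the polynomial of the line. For row $y$, these are values $Q_w(x,y)$ with $x\in S\cup D_y\cup E_1$. For column $x$, they are values $Q_w(x,y)$ with $y\in T\cup E_2$.

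Put $G=(S\cup E_1)\times(T\cup E_2)$. Summing over the line proofs and adding the rest of $\psi$, we obtain $\varphi_0\in\F^D$ and $\theta\in\F^G$ with
\begin{equation}\label{eq:reduced}
 \langle\psi,w\rangle=\langle\varphi_0,f_w\rangle+\langle\theta,Q_w\rangle\quad(w\in W),
 \qquad|\varphi_0|+|\theta|\le a^{k-1}|\psi|.
\end{equation}

\paragraph{Leakage of the grid.}
By Lemma~\ref{lem:extra}, $G$ is a coprime grid. Put $h=(d_1-m_1,\ d_2-1)$. Then $h_1>m_1$ and $h_2\ge2m_2-5\ge m_2$. Let $R$ be any polynomial with $\deg_xR<h_1$ and $\deg_yR<h_2$. By Lemma~\ref{lem:solutions}, $(y-x^{m_1})R$ equals $Q_w$ for some $w\in W$, and this $w$ lies in $W_0$. So~\eqref{eq:reduced} gives $\langle\theta,(y-x^{m_1})R\rangle=0$. In other words, $(y-x^{m_1})\theta\in\cB_h$.

Decompose this word by Theorem~\ref{thm:expansion}. By Lemma~\ref{lem:extra}(iii), we may divide by $y-x^{m_1}$ on $G$. We get $\theta=\sum_\ell\theta_\ell$, where $(y-x^{m_1})\theta_\ell$ is a line word on $\ell$, and the lines $\ell$ have total length at most $K|\theta|$.

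If $\ell$ is the row $y_0$, then $\theta_\ell$ annihilates every multiple of $y_0-x^{m_1}$ of degree less than $d_1$. On polynomials of degree less than $d_1$, it is therefore a combination of the evaluations at the $m_1$ distinct roots of $x^{m_1}=y_0$. These roots lie in $D\cup E(m,C)$ by Lemma~\ref{lem:extra}(ii). At each of them, $Q_w(x,y_0)=f_w(x)$.

If $\ell$ is the column $x_0$, then $\theta_\ell$ annihilates every multiple of $y-x_0^{m_1}$ of degree less than $d_2$. So $\langle\theta_\ell,Q_w\rangle$ is a fixed multiple of $Q_w(x_0,x_0^{m_1})=f_w(x_0)$, and $x_0\in E(m,C)$.

In both cases $\langle\theta_\ell,Q_w\rangle$ is a fixed combination of at most $|\ell|$ values of $f_w$. Thus $\langle\psi,w\rangle$ is a fixed combination of at most $|\varphi_0|+K|\theta|\le a^k|\psi|$ values of $f_w$ on $D\cup E(m,C)$.
\end{proof}

\section{Arithmetization and parameter selection}\label{sec:pcp}

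Let $n$ be the product of the first several primes larger than $70$. By Chebyshev's estimates, its prime factors are $O(\log n)$. So for each large $n_0$ there is such an $n$ between $n_0$ and $O(n_0\log n_0)$. Let $q$ and $p$ be the least primes allowed in Section~\ref{sec:groups}. Then $q=O(\log n)$, and $p=n^{O(1)}$ by Linnik's theorem. All these parameters and the proximity proofs can be computed in time polynomial in $n$. Put
\[
 c=a^{k(n)}=\polylog n.
\]

\subsection{A zero-knowledge constraint system}

\begin{proposition}\label{prop:system}
Given a circuit with $s\le n/6$ NAND gates, one can construct in time polynomial in $n$ a system of $n\polylog n$ constraints on $n\polylog n$ variables over $\F$. Each constraint reads $O(\log n)$ variables and is computed by a Boolean circuit of size $\polylog n$. Moreover:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item from a satisfying assignment of the circuit one can efficiently sample a solution of the system that is perfect zero knowledge against $n/(8c)$ queries;
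\item if the circuit is unsatisfiable, every assignment to the variables violates at least $n/(1+28qc)$ constraints.
\end{enumerate}
\end{proposition}

\begin{proof}
Give gate $i\in\{0,\dots,s-1\}$ the slots $3i$ and $3i+1$ for its inputs and the slot $3i+2$ for its output. Choose $\kappa$ with $3s\le2^\kappa\le n$. Let $\tau$ be a permutation of $\{0,\dots,2^\kappa-1\}$ that cyclically permutes the slots of each wire and fixes the unused slots.

By Bene\v s routing~\cite{Ben65}, we can compute a factorization $\tau=\tau_1\circ\dots\circ\tau_N$ with $N=2\kappa-1$, in which $\tau_j(i)-i\in\{0,\pm2^{b_j}\}$ for all $i$ and some integer $b_j$. Extend these permutations by the identity to $\{0,\dots,n-1\}$. Identify slot $i$ with $g^i$, where $g$ generates $\mu_n$.

We use polynomials of degree less than $n$ that take the values $0$ and $1$ on $\mu_n$. Let $\alpha_{j,\epsilon}$ indicate the slots with $\tau_j(i)-i=\epsilon2^{b_j}$. Let $\beta$ indicate the first slot of each gate, and let $\beta'$ indicate the output slot of the circuit. Given polynomials $f_0,\dots,f_{N-1}$, put $f_N=f_0$ and define
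\begin{align*}
 P_j(x)&=f_j(x)-\sum_{\epsilon\in\{-1,0,1\}}\alpha_{j,\epsilon}(x)\,f_{j-1}\bigl(g^{\epsilon2^{b_j}}x\bigr)\qquad(1\le j\le N),\\
 P_{N+1}(x)&=f_0(x)^2-f_0(x),\\
 P_{N+2}(x)&=\beta(x)\bigl(f_0(g^2x)+f_0(x)f_0(gx)-1\bigr),\\
 P_{N+3}(x)&=\beta'(x)\bigl(f_0(x)-1\bigr).
\end{align*}
The first $N$ polynomials vanish on $\mu_n$ exactly when $f_j=f_{j-1}\circ\tau_j$ there for every $j$. This forces $f_0$ to be constant on the slots of each wire. Hence the circuit is satisfiable if and only if all $P_j$ vanish on $\mu_n$ for some choice of $f_0,\dots,f_{N-1}$. If all $f_j$ have degree less than $2n$, then all $P_j$ have degree less than $5n$.

\paragraph{The system.}
Since $q>6\omega(n)$, we can choose a palette $C$ for $n$ and six further colors, none of them equal to $1$. Let $D$ be the union of the six cosets of $\mu_n$ with the latter colors. The variables are tables on $D$ for $f_0,\dots,f_{N-1}$ and $u_1,\dots,u_{N+3}$, each with its own proximity proof. We use $d=2n$ for the $f_j$ and $d=4n$ for the $u_j$. The constraints are the checks of these proofs and the equations
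\begin{equation}\label{eq:identity}
 P_j(x)=(x^n-1)\,u_j(x)\qquad(x\in D,\ 1\le j\le N+3),
\end{equation}
evaluated on the tables. They make sense because $gD=D$. The bounds on sizes follow from Lemma~\ref{lem:solutions}.

\paragraph{Completeness and zero knowledge.}
A satisfying assignment determines the values of every $f_j$ on $\mu_n$, with zeros in the unused slots. The prover chooses the $f_j$ independently and uniformly among the polynomials of degree less than $2n$ with these values. It sets $u_j=P_j/(x^n-1)$ and samples the honest proximity proofs independently. All constraints hold.

By Theorem~\ref{thm:proximity}, we may run the algorithm of Lemma~\ref{lem:simulation} separately for each proximity proof. Answering $n/(8c)$ queries in total requires at most $n/4$ values of the $f_j$ and $u_j$, at points of $D\cup E(n,C)$. These points have colors different from $1$. So each required value is computable from at most four values of the $f_j$ at points outside $\mu_n$.

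Each $f_j$ is a fixed polynomial plus $x^n-1$ times a uniform polynomial of degree less than $n$. Therefore any $n$ distinct values of the $f_j$ outside $\mu_n$ are independent and uniform, even when chosen adaptively. The simulator supplies a fresh uniform field element for each new value and remembers it. This proves (i).

\paragraph{Soundness.}
Let the circuit be unsatisfiable, and let an assignment violate $\nu$ constraints. By Theorem~\ref{thm:proximity}, changing at most $7qc\nu$ table entries turns all tables into polynomials with the prescribed degree bounds. For these polynomials, some $P_j$ does not vanish on $\mu_n$. Then $P_j-(x^n-1)u_j$ is nonzero and has degree less than $5n$. Since $|D|=6n$, equation~\eqref{eq:identity} fails for this $j$ at more than $n$ points. Each changed entry occurs in at most four of these equations. Thus $\nu+28qc\nu\ge n$, proving (ii).
\end{proof}

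\subsection{Constant query complexity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
At a constant-factor cost in size, assume that the circuit consists of NAND gates. Start with the system of Proposition~\ref{prop:system}. Represent each field element by $\lceil\log_2p\rceil$ bits, read modulo $p$. Replace each constraint by the gates of its Boolean circuit and a condition on the output, with a new variable for each wire. Form the usual constraint graph, with one vertex for each gate condition, one vertex for each bit, and an edge for each occurrence of a bit in a condition.

This graph has constant alphabet and size $n\polylog n$. Each violated field constraint forces a violated edge of its own. So if the circuit is unsatisfiable, then $\unsat\ge1/\polylog n$.

Apply Theorem~\ref{thm:dinur} $O(\log\log n)$ times. The resulting graph has size $n\polylog n$, and its $\unsat$ is at least a positive constant when the circuit is unsatisfiable. The proof is an assignment to this graph, written in binary. The verifier checks a constant number of independent random edges.

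The honest prover samples a solution as in Proposition~\ref{prop:system}(i) and applies the completeness maps. By their locality, each bit of the final proof is an efficiently computable function of $c'=\polylog n$ variables of the field system, at positions that depend only on the circuit. The simulator answers a bit query by asking the simulator of Proposition~\ref{prop:system} for these variables. This is exact for up to $n/(8cc')$ queries. Since $cc'=\polylog n$, we can choose $n=(s+b)\polylog(s+b)$ so that $n\ge6s$ and $n\ge8cc'b$.
\end{proof}

\subsection{A constant fraction of the proof}

The last step combines the symbol redistribution of Alon, Edmonds, and Luby~\cite{AEL95} with the coset encoding of Ozarow and Wyner~\cite{OW84}.

\begin{proof}[Proof of Theorem~\ref{thm:fraction}]
Let $\pi$ be the proof of Theorem~\ref{thm:main} with $b=s$. Take an explicit $\Delta$-regular bipartite multigraph with $L_0=s\polylog s$ vertices on each side, where $L_0\ge|\pi|$, whose second normalized singular value $\lambda$ satisfies $2\lambda^2L_0\le b$. A power of a constant-degree expander achieves this with $\Delta=\polylog s$. Pad $\pi$ with zeros and place its bits on the left vertices.

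Suppose that all edges from a left set $A$ end in a right set $B$ with $|B|\le L_0/2$. The expander mixing lemma gives $|A|\le|A|/2+\lambda\sqrt{|A|L_0/2}$, so $|A|\le b$.

Split each bit of $\pi$ into $\Delta$ random shares summing to it modulo two, one for each incident edge. Let $\Gamma$ be a $\Delta\times\Delta'$ generator matrix of an explicit binary code with $\Delta'=O(\Delta)$ and distance at least $2\delta\Delta'$, for an absolute constant $\delta>0$. At a right vertex with share vector $z$, store a uniformly random block $\xi\in\F_2^{\Delta'}$ with $\Gamma\xi=z$. These blocks form the new proof, of length $L=\Delta'L_0$.

Every string determines shares, and hence a string $\pi$. The verifier recovers each bit it needs by reading $\Delta$ blocks. Completeness and soundness are unchanged, and the number of queries is $\polylog s$.

Any fewer than $2\delta\Delta'$ bits of a block are uniform and independent of its shares, because they support no nonzero codeword. The simulator therefore answers new queries with uniform bits, until a query would bring the number of bits read in some block to at least $2\delta\Delta'$. It then \emph{opens} that block by revealing its shares one at a time. A share is uniform unless it is the last unrevealed share of its left vertex. In that case, the simulator obtains the bit of $\pi$ from the simulator of Theorem~\ref{thm:main} and sets the share accordingly. Finally, it samples the block conditioned on its shares and the earlier answers.

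A reader making at most $\delta L$ queries opens at most $L_0/2$ blocks. So at most $b$ bits of $\pi$ are requested, and the simulation is exact.
\end{proof}

\appendix

\section{Curves on coprime grids}\label{app:curves}

We use the following arithmetic input. The degree of a rational function is its number of poles, counted with multiplicity.

\begin{theorem}[Corvaja and Zannier {\cite[Theorem~2]{CZ13}}]\label{thm:cz}
Let $X$ be a smooth projective irreducible curve of genus $\gamma$ over $\overline\F_p$. Let $u,v$ be rational functions on $X$ that have nonzero differentials and are multiplicatively independent modulo constants. Let $\Sigma$ be the set of their zeros and poles, and put $\chi=|\Sigma|+2\gamma-2$. Then
\[
 \sum_{z\in X\setminus\Sigma}\min\{\operatorname{ord}_z(1-u),\operatorname{ord}_z(1-v)\}
 \le\max\Bigl\{3\sqrt[3]{2}\,(\chi\deg u\deg v)^{1/3},\ \frac{12\deg u\deg v}{p}\Bigr\}.
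\]
\end{theorem}

\begin{lemma}[Few grid points on a curve]\label{lem:curve}
Let $S\times T$ be a coprime grid. Let $F\in\overline\F[x,y]$ be irreducible, with $\deg_xF=e_1$ and $\deg_yF=e_2$, where $1\le e_i\le\eta m_i$. Then $F$ has at most $(e_2m_1+e_1m_2)/5$ zeros on $S\times T$.
\end{lemma}

\begin{proof}
We first bound the number of zeros in one product $\alpha\mu_{m_1}\times\beta\mu_{m_2}$ by
\begin{equation}\label{eq:coset}
 12\,(m_1m_2)^{1/3}(e_1e_2)^{2/3}.
\end{equation}
This quantity is at least $12e_1e_2$. Let $X$ be the smooth projective model of the curve $F=0$. On $X$, the functions $x$ and $y$ have degrees $e_2$ and $e_1$. Both degrees are positive and less than $p$, so $dx$ and $dy$ are nonzero.

Suppose that $x^iy^j$ is constant on $X$ for some $(i,j)\ne(0,0)$. We may take $i,j$ coprime, and both are nonzero. Then $F$ is a binomial with $|i|=e_1$ and $|j|=e_2$. The ratio $(\xi,\zeta)$ of two zeros in the product satisfies $\xi^i=\zeta^{-j}\in\mu_{m_1}\cap\mu_{m_2}=\{1\}$. So there are at most $e_1e_2$ such zeros.

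Otherwise, apply Theorem~\ref{thm:cz} to $u=(x/\alpha)^{m_1}$ and $v=(y/\beta)^{m_2}$. Their differentials are nonzero because $p\nmid m_1m_2$. We have $\deg u\deg v=m_1m_2e_1e_2$ and
\[
 \chi\le2(e_1+e_2)+2(e_1-1)(e_2-1)-2=2e_1e_2.
\]
Every zero in the product lies under a point of $X\setminus\Sigma$ with $u=v=1$. Since $p>m_1m_2$, the theorem gives~\eqref{eq:coset}.

Put $\Theta=e_2m_1+e_1m_2$. We have $e_1e_2\le\eta^2m_1m_2$ and $\Theta\ge2\sqrt{m_1m_2e_1e_2}$, so~\eqref{eq:coset} is at most $6\eta^{1/3}\Theta$. There are at most $49$ products of cosets. Each additional column contains at most $e_2$ zeros, and each additional row at most $e_1$. The total is at most $(294\eta^{1/3}+1/10)\Theta\le\Theta/5$.
\end{proof}

\section{Inner generation for Reed-Solomon codes}\label{app:inner}

We keep the hypotheses of Theorem~\ref{thm:inner}. We first show that the word is supported on the lines inside $Z$, and then decompose it along those lines.

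\subsection{Interpolation on a curve}

\begin{lemma}\label{lem:interpolation}
Let $F$ be as in Lemma~\ref{lem:curve}, and put $g_i=\lfloor m_i/2\rfloor$. Every function on the set $Y$ of zeros of $F$ in $S\times T$ is the restriction of a polynomial with $\deg_x\le e_1+g_1$ and $\deg_y\le e_2+g_2$.
\end{lemma}

\begin{proof}
Modulo multiples of $F$, the polynomials with $\deg_x\le g_1$ and $\deg_y\le g_2$ form a space of dimension
\[
 e_2(g_1+1)+e_1(g_2+1)-e_1e_2\ge(1/2-\eta)(e_2m_1+e_1m_2)>|Y|,
\]
by Lemma~\ref{lem:curve}. So one of them, say $G$, vanishes on $Y$ and is not divisible by $F$.

Homogenize $F$ and $G$ to bidegrees $e=(e_1,e_2)$ and $g=(g_1,g_2)$ on $\PP^1\times\PP^1$. They have no common component, so they cut out a finite scheme containing $Y$. Its ideal sheaf $\mathcal I$ has the Koszul resolution
\[
 0\longrightarrow\cO\longrightarrow\cO(g)\oplus\cO(e)\longrightarrow\mathcal I(e+g)\longrightarrow0.
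\]
The groups $H^1(\cO(g))$, $H^1(\cO(e))$, and $H^2(\cO)$ vanish. Hence $H^1(\mathcal I(e+g))=0$. The sections of $\cO(e+g)$ therefore restrict onto all functions on the finite scheme, and so onto all functions on $Y$.
\end{proof}

\subsection{Proof of inner generation}

\begin{proof}[Proof of Theorem~\ref{thm:inner}]
Let $A\subseteq S$ and $B\subseteq T$ index the columns and rows contained in $Z$. Since $|T|>r_2$, a point $x_0\in S$ lies in $A$ exactly when $x-x_0$ divides $P$. The same holds for rows. Thus
\[
 P_A(x)=\prod_{x_0\in A}(x-x_0),\qquad P_B(y)=\prod_{y_0\in B}(y-y_0)
\]
divide $P$. In particular, $|A|\le r_1<h_1$ and $|B|\le r_2<h_2$.

\paragraph{The support lies on lines.}
Let $F_1,\dots,F_t$ be the distinct irreducible factors of $P$ that involve both variables. Define arrays over $\overline\F$ by
\[
 M_j=P_AP_BF_1\cdots F_j\,M\qquad(0\le j\le t).
\]
The polynomial $P_AP_BF_1\cdots F_t$ vanishes on $Z$, so $M_t=0$.

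Suppose that $M_j=0$ for some $j\ge1$. Then $M_{j-1}$ is supported on the zeros of $F_j$. The multiplier defining $M_{j-1}$ divides $P$, so $M_{j-1}$ annihilates every polynomial with $\deg_x\le h_1-1-r_1$ and $\deg_y\le h_2-1-r_2$. The degrees of $F_j$ satisfy $1\le e_i\le r_i$. Hence $m_i\ge1/\eta$, and
\[
 e_i+g_i\le r_i+m_i/2\le h_i-1-r_i.
\]
By Lemma~\ref{lem:interpolation}, $M_{j-1}$ annihilates the indicator function of each point of its support. Thus $M_{j-1}=0$. By descending induction $M_0=0$, which says that $M$ is supported on $(A\times T)\cup(S\times B)$.

\paragraph{Decomposition along the lines.}
For $x_0\in A$, let $L(x)$ be the polynomial of degree less than $|A|$ that is $1$ at $x_0$ and $0$ on the rest of $A$. Pair $M$ with $L(x)P_B(y)R(y)$, where $\deg R<h_2-|B|$. This shows that the column $M(x_0,\cdot)$ annihilates every multiple of $P_B$ of degree less than $h_2$. On polynomials of degree less than $h_2$, this column therefore acts as a combination of the evaluations on $B$. Subtracting that combination gives a line word on column $x_0$ that agrees with $M$ outside the rows in $B$.

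Subtract these line words from $M$, one for each $x_0\in A$. The remainder lies in $\cB_h$ and is supported on $S\times B$. Pair it with products of a Lagrange polynomial for $B$ and an arbitrary polynomial in $x$ of degree less than $h_1$. This shows that each of its rows is a line word. All the lines used are contained in $Z$.
\end{proof}

\end{document}
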